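\documentclass[12pt,a4paper,reqno]{amsart}

\usepackage{amssymb}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{question}[proposition]{Question}

\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{example}[proposition]{Example}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\GA}{\mathrm{GA}}
\newcommand{\TA}{\mathrm{TA}}
\newcommand{\EA}{\mathrm{EA}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\diag}{\mathrm{diag}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}

\title[One variable suffices to tame a plane automorphism]{One variable suffices to tame a plane automorphism over a Dedekind $\Q$-algebra}
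\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every automorphism of $R[x,y]$ over a Dedekind domain $R\supset\Q$ becomes tame when a single variable is adjoined. In particular, every automorphism of $\C^3$ which fixes one of the three coordinates is tame as an automorphism of $\C^4$. Berson, van den Essen and Wright proved this with two new variables, and Nagata's automorphism shows that at least one is needed. The main step is a generation theorem for relative elementary groups of polynomial automorphisms in dimension at least three.
\end{abstract}

\maketitle

\section{Introduction}

Let $R$ be a commutative $\Q$-algebra and let $\GA_n(R)$ be the group of $R$-algebra automorphisms of $A=R[x_1,\dots,x_n]$. We write an automorphism as the list of the images of the variables, and we compose automorphisms as maps of rings. An automorphism is \emph{elementary} if it adds to one variable a polynomial $h$ in the other variables and fixes these. The elementary automorphisms generate a group $\EA_n(R)$, and together with $\GL_n(R)$ they generate the group $\TA_n(R)$ of \emph{tame} automorphisms. For $\phi\in\GA_n(R)$ we denote by $\phi^{[m]}\in\GA_{n+m}(R)$ the extension which fixes $m$ new variables.

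If $R$ is a field, then $\GA_2(R)=\TA_2(R)$ by the theorem of Jung and van der Kulk \cite{Jun42,vdK53}. This fails already for $R=\C[t]$: the automorphism
\begin{equation}\label{eq:nagata}
\nu=(x-2y\Delta-t\Delta^2,\;y+t\Delta),\qquad \Delta=tx+y^2,
\end{equation}
is not tame over $\C[t]$ \cite{Nag72}, and by the theorem of Shestakov and Umirbaev \cite{SU04} it is not tame as an automorphism of $\C[t,x,y]$ over $\C$ either. On the other hand, Smith \cite{Smi89} showed that $\nu^{[1]}$ is tame. Further classes of plane automorphisms and coordinates were shown to become tame after adjoining variables in \cite{EV01,Ber02,Edo05}. Finally Berson, van den Essen and Wright \cite{BEW12} proved this for all plane automorphisms over a regular ring. For a Dedekind domain containing $\Q$ they showed that $\phi^{[2]}$ is always tame. As far as we know, it has remained open, even for $R=\C[t]$, whether a single variable always suffices, as it does for $\nu$. We show that it does.

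\begin{theorem}\label{thm:main}
Let $R$ be a Dedekind domain containing $\Q$. Then $\phi^{[1]}\in\TA_3(R)$ for every $\phi\in\GA_2(R)$. More precisely, $\phi^{[1]}$ is the product of an element of $\GL_2(R)$ and an element of $\EA_3(R)$.
\end{theorem}

By Nagata's example, the number of new variables is optimal. The proof requires information on congruence subgroups. For an ideal $I\subset R$, let $\EA_n(R,I)$ be the smallest normal subgroup of $\EA_n(R)$ which contains the elementary automorphisms with $h\in IA$. We describe it in the following terms.

\begin{definition}\label{def:frame}
A \emph{frame} of $A$ is the $\Q$-span $V\subset A$ of a system of $n$ variables of $A$ over $R$. The standard frame is $V_0=\Q x_1+\dots+\Q x_n$. For a linear form $e\colon V\to\Q$, let $D_e$ be the $R$-derivation of $A$ which restricts to $e$. If $e\neq0$, it is a partial derivative with kernel $R[\ker e]$.

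A \emph{shear} of $V$ is an automorphism $\exp(hD_e)$ with $h\in\ker D_e$. It is an \emph{$I$-shear} if $h\in IA$. A \emph{neighbour} of $V$ is a frame of the form
$$P+\Q\,(u+p(v)),$$
where $P\subset V$ is a hyperplane, $u\in V\setminus P$, $v\in P\setminus\{0\}$, and $p$ is a polynomial in one variable over $R$.
\end{definition}

The group $\EA_n(R,I)$ is generated by the $I$-shears of all the frames $\phi(V_0)$, $\phi\in\EA_n(R)$. In section~\ref{sec:relative} we show that one step away from $V_0$ is enough.

\begin{theorem}\label{thm:generators}
Let $n\geq3$ and let $I$ be an ideal of a $\Q$-algebra $R$.
\begin{enumerate}[$(1)$]
\item The group $\EA_n(R,I)$ is generated by the $I$-shears of the neighbours of $V_0$.
\item The group $\EA_n(R,I^2)$ is contained in the group generated by the $I$-shears of $V_0$.
\end{enumerate}
\end{theorem}

These are nonlinear counterparts of classical results on relative groups of elementary matrices \cite{Tit76,Vas81}. In section~\ref{sec:modification} we apply the same method to the simplest affine modification in the sense of \cite{KZ99}, where one variable is divided by an element of $R$. In dimension two this operation creates wild automorphisms from tame ones, and $\nu$ arises in this way. In higher dimension we have the following result.

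\begin{theorem}\label{thm:modification}
Let $n\geq3$ and let $t$ be a nonzerodivisor of a $\Q$-algebra $R$. Every element of $\EA_n(R,tR)$ extends to an automorphism of $R[x_1/t,x_2,\dots,x_n]$ which is a product of elementary automorphisms in the variables $x_1/t,x_2,\dots,x_n$.
\end{theorem}

Section~\ref{sec:dvr} deals with a discrete valuation ring. There every plane automorphism can be reached from the tame ones by composing and modifying, and a refinement of Theorem~\ref{thm:modification} allows us to use the same extra variable at every stage. Chains of modifications of this kind appear in Sathaye's work on $\mathbb A^2$-fibrations \cite{Sat83}, and they were used to construct coordinates in \cite{EV01,Lew13}.

In section~\ref{sec:patching} we pass to Dedekind domains by the patching method of Quillen and Suslin \cite{Qui76,Sus77}. It was adapted to stable tameness in \cite{BEW12}; by Theorem~\ref{thm:generators} it works without any new variables. The last section contains the consequence for affine three-space.

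\section{Generators of the relative elementary group}\label{sec:relative}

We begin with three simple observations. First, for $\phi\in\GA_n(R)$, the $I$-shears of $\phi(V)$ are the conjugates by $\phi$ of the $I$-shears of $V$.

Second, for $n\geq2$ the group $\GL_n(\Q)$ is generated by elementary and diagonal matrices, so it normalizes $\EA_n(R)$ and $\EA_n(R,I)$. Hence the shears of $V_0$ lie in $\EA_n(R)$, and the $I$-shears of $V_0$ lie in $\EA_n(R,I)$.

Third, we have polarization: if $W'$ is a proper subspace of a finite dimensional $\Q$-vector space $W$, then the $k$-th symmetric power of $W$ is spanned by the $k$-th powers of the elements of $W\setminus W'$. We mostly use it in the following form.

\begin{lemma}\label{lem:powers}
Let $P$ be a hyperplane in a frame $V$, and let $e\colon V\to\Q$ be a linear form with $e|_P\neq0$. Fix $u\in V\setminus P$. Then every $I$-shear $\exp(hD_e)$ is a product of shears
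$$\exp(cf^kD_e)\quad\text{with } c\in I,\ k\geq0,\ f\in u+P,\ e(f)=0.$$
\end{lemma}

\begin{proof}
The element $h$ is a polynomial in a basis of $\ker e$ with coefficients in $I$, and $P\cap\ker e$ is a proper subspace of $\ker e$. So $h$ is a sum of terms $cf^k$ with $c\in I$ and $f\in\ker e\setminus P$. After rescaling $f$ and $c$ we have $f\in u+P$.
\end{proof}

For the rest of this section we let $n\geq3$, and we fix an ideal $I\subset R$ and a subgroup $H\subset\GA_n(R)$.

\begin{definition}
A frame is \emph{good} if all its $I$-shears belong to $H$. It is \emph{very good} if all its neighbours are good. A hyperplane $P$ of a frame $V$ is \emph{good in $V$} if the frames
$$P+\Q\,(u+h),\qquad h\in R[P],$$
are good, where $u\in V\setminus P$. This family of frames does not depend on the choice of $u$.
\end{definition}

Every frame is a neighbour of itself, so a very good frame is good.

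\begin{lemma}\label{lem:splitting}
If $V$ is very good, then every hyperplane $P\subset V$ is good in $V$.
\end{lemma}

\begin{proof}
Let $W=P+\Q(u+h)$ with $u\in V\setminus P$ and $h\in R[P]$. By polarization we can write
$$h=p_1(\ell_1)+\dots+p_m(\ell_m),$$
where the $\ell_j\in P\setminus\{0\}$ are pairwise nonproportional and the $p_j$ are polynomials in one variable over $R$. We prove that $W$ is good by induction on $m$. If $m\leq1$, then $W$ is a neighbour of $V$.

Let $m\geq2$ and consider an $I$-shear of $W$ with direction $D_e$. If $e|_P=0$, it is also an $I$-shear of $V$. Otherwise we may assume by Lemma~\ref{lem:powers} that it is $\exp(cf^kD_e)$ with $c\in I$, $f\in u+h+P$ and $e(f)=0$. The elements $f,\ell_1,\ell_2$ of $W$ are linearly independent. Hence there are linear forms $e_1,e_2$ on $W$ with
$$e=e_1+e_2,\qquad e_j(f)=e_j(\ell_j)=0\quad(j=1,2).$$
The derivations $cf^kD_{e_1}$ and $cf^kD_{e_2}$ commute, so
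$$\exp(cf^kD_e)=\exp(cf^kD_{e_1})\exp(cf^kD_{e_2}).$$
Now $D_{e_j}$ kills $f-p_j(\ell_j)$ and maps $P$ to $\Q$. It therefore maps the frame
$$W_j=P+\Q\,(f-p_j(\ell_j))=P+\Q\,(u+h-p_j(\ell_j))$$
to $\Q$, and $\exp(cf^kD_{e_j})$ is an $I$-shear of $W_j$. By induction $W_1$ and $W_2$ are good.
\end{proof}

The next lemma moves a good hyperplane. The variable outside the hyperplane is used to store the coefficient of a shear, which is the idea behind Smith's argument \cite{Smi89}.

\begin{lemma}\label{lem:moving}
Let $P$ be good in $V$ and let $w\in V\setminus P$. Let $L\subset P$ be a hyperplane, $u\in P\setminus L$, $v\in L$, and let $p$ be a polynomial in one variable over $R$. Then $P'=L+\Q(u+p(v))$ is good in the frame $P'+\Q w$.
\end{lemma}

\begin{proof}
Note that $R[P']=R[P]$. We have to show that $W=P'+\Q w'$ is good for every $w'\in w+R[P]$. Consider an $I$-shear $\sigma$ of $W$ with direction $D_e$. If $e|_{P'}=0$, then $\sigma$ is an $I$-shear of the good frame $V$. Otherwise we may assume by Lemma~\ref{lem:powers} that
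$$\sigma=\exp(sD_e),\qquad s=cf^k,\quad c\in I,\quad f\in w'+P',\quad e(f)=0.$$
Since $f\in w+R[P]$, the frame $V_1=P+\Q f$ is good.

The automorphism $\sigma$ fixes $f$, sends $\ell\in L$ to $\ell+e(\ell)s$, and satisfies
$$\sigma(u)-u=e(u+p(v))\,s+p(v)-p(v+e(v)s)\in I\cdot R[L,f].$$
Let $\alpha$ be the $I$-shear of $V_1$ which fixes $f$ and $u$ and agrees with $\sigma$ on $L$. Then $\alpha^{-1}\sigma$ fixes $f$ and $L$, and it adds an element of $I\cdot R[L,f]$ to $u$. So it is an $I$-shear of $V_1$ as well, and $\sigma\in H$.
\end{proof}

\begin{lemma}\label{lem:pencil}
Let $V$ be a frame and let $v\in V\setminus\{0\}$. If all hyperplanes containing $v$ are good in $V$, then $V$ is very good.
\end{lemma}

\begin{proof}
Let $W=P+\Q(u+p(b))$, with $b\in P\setminus\{0\}$, be a neighbour of $V$. If $v\in P$, then $W$ is good by assumption. If $v\notin P$, we may take $u=v$ after rescaling $p$. Since $n\geq3$, there is a hyperplane $\Pi\subset V$ which contains both $v$ and $b$, and $\Pi$ is good in $V$. Put $L=\Pi\cap P$ and choose $w\in P\setminus\Pi$. Then $b\in L$, and Lemma~\ref{lem:moving} shows that
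$$L+\Q\,(v+p(b))+\Q w=W$$
is good.
\end{proof}

\begin{proposition}\label{prop:criterion}
If $V_0$ is very good, then $\EA_n(R,I)\subset H$.
\end{proposition}

\begin{proof}
We claim that every neighbour $V'=P+\Q(u+p(v))$ of a very good frame $V$ is very good. By Lemma~\ref{lem:pencil} it suffices to show that every hyperplane $\Pi'\subset V'$ containing $v$ is good in $V'$. For $\Pi'=P$ this follows from Lemma~\ref{lem:splitting}. Otherwise put $L=\Pi'\cap P$. Then $v\in L$, and
$$\Pi'=L+\Q\,(u_1+p(v))\quad\text{for some }u_1\in u+P.$$
The hyperplane $\Pi=L+\Q u_1$ is good in $V$ by Lemma~\ref{lem:splitting}. Choose $w\in P\setminus L$. By Lemma~\ref{lem:moving}, $\Pi'$ is good in $\Pi'+\Q w=V'$. This proves the claim.

By polarization, every element of $\EA_n(R)$ is a product of shears $\sigma$ which fix a hyperplane $P\subset V_0$ pointwise and send some $u\in V_0\setminus P$ to $u+p(v)$, with $v\in P\setminus\{0\}$. For such a $\sigma$ and any automorphism $\phi$, the frame $\phi\sigma(V_0)$ is a neighbour of $\phi(V_0)$. By the claim and induction, $\phi(V_0)$ is very good for all $\phi\in\EA_n(R)$. So $H$ contains all conjugates under $\EA_n(R)$ of the $I$-shears of $V_0$.
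\end{proof}

\begin{proof}[Proof of Theorem~$\ref{thm:generators}$]
$(1)$ Let $H$ be the group generated by the $I$-shears of the neighbours of $V_0$. Every neighbour is the image of $V_0$ under a shear of $V_0$, so $H\subset\EA_n(R,I)$. Proposition~\ref{prop:criterion} gives the other inclusion.

$(2)$ Let $H$ be the group generated by the $I$-shears of $V_0$. By Proposition~\ref{prop:criterion}, applied to the ideal $I^2$, it suffices to show that $H$ contains the $I^2$-shears of any neighbour $W=P+\Q(u+p(v))$ of $V_0$. Let $D_e$ be the direction of such a shear. If $e|_P=0$, it is a shear of $V_0$. Otherwise, by Lemma~\ref{lem:powers} and after adding an element of $P$ to $u$, it is enough to treat
$$\sigma=\exp(abf^kD_e),\qquad a,b\in I,\quad f=u+p(v),\quad e(f)=0.$$
If $e(v)=0$, then $D_e(u)=0$, and $\sigma$ is again an $I$-shear of $V_0$.

Suppose that $e(v)\neq0$. As $\dim P\geq2$, there is a nonzero $w\in P\cap\ker e$. Choose a linear form $e'$ on $W$ with $e'(w)=1$ and $e'(v)=e'(f)=0$, and put
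$$\alpha=\exp(awD_e),\qquad\beta=\exp(bf^kD_{e'}).$$
Since $D_{e'}(u)=0$, the automorphism $\beta$ is an $I$-shear of $V_0$. Let $\alpha_0$ be the $I$-shear of $V_0$ which fixes $u$ and agrees with $\alpha$ on $P$. Then $\alpha_0^{-1}\alpha$ fixes $P$ and adds an element of $I\cdot R[P]$ to $u$, so $\alpha\in H$. Finally $\beta$ commutes with $D_e$ and $\beta(w)=w+bf^k$. This gives Smith's commutator formula
$$\beta\alpha\beta^{-1}\alpha^{-1}=\exp\bigl(a(w+bf^k)D_e\bigr)\exp(-awD_e)=\sigma,$$
and thus $\sigma\in H$.
\end{proof}

\section{Modification along a hyperplane}\label{sec:modification}

Let $n\geq3$, let $t\in R$ be a nonzerodivisor, and put
$$x_1'=x_1/t,\qquad A'=R[x_1',x_2,\dots,x_n]\subset A[t^{-1}].$$
We consider two groups of automorphisms of $A'$, both defined with respect to the variables $x_1',x_2,\dots,x_n$. The first one, denoted by $E'$, is the relative elementary group of the ideal $tR$. The second one is
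$$U=\bigl\{(x_1'+q,\rho)\;;\;q\in R[x_2,\dots,x_n],\ \rho\in\EA_{n-1}(R)\bigr\},$$
where $\rho$ acts on $x_2,\dots,x_n$. Both are contained in the elementary group of $A'$, in which $E'$ is normal. So $UE'$ is a group, and Theorem~\ref{thm:modification} follows from the next statement.

\begin{proposition}\label{prop:modification}
Every element of $\EA_n(R,tR)$ extends to an automorphism of $A'$ which belongs to $UE'$.
\end{proposition}

\begin{proof}
Let $H\subset\GA_n(R)$ be the subgroup of those automorphisms whose extension to $A[t^{-1}]$ restricts to an element of $UE'$ on $A'$. We use the terminology of section~\ref{sec:relative} with $I=tR$.

$(a)$ \emph{Every shear $\exp(hD_e)$ of $V_0$ with $e(x_1)=0$ belongs to $H$.} Write $h=h_0+x_1h_1$ with $h_0\in R[x_2,\dots,x_n]$ and $h_1\in A$. Both summands are killed by $D_e$. The factor $\exp(h_0D_e)$ comes from a shear of the standard frame of $R[x_2,\dots,x_n]$, so it lies in $U$. The factor $\exp(tx_1'h_1D_e)$ is a $tR$-shear of the standard frame of $A'$, so it lies in $E'$.

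$(b)$ \emph{Every $tR$-shear $\exp(hD_e)$ of $V_0$ with $e(x_1)\neq0$ belongs to $H$.} We may assume that $e(x_1)=1$. For $j\geq2$ put
$$y_j=x_j-e(x_j)x_1=x_j-e(x_j)tx_1'.$$
Then $h=t\,q(y_2,\dots,y_n)$ for a polynomial $q$ over $R$. The shear fixes the $y_j$ and adds $q(y_2,\dots,y_n)$ to $x_1'$. Hence it is the conjugate of $(x_1'+q(x_2,\dots,x_n),x_2,\dots,x_n)\in U$ by $(x_1',y_2,\dots,y_n)\in E'$.

By $(a)$ and $(b)$, the frame $V_0$ is good. Let $P\subset V_0$ be a hyperplane containing $x_1$. Each frame $P+\Q(u+h)$, with $u\in V_0\setminus P$ and $h\in R[P]$, is the image of $V_0$ under a shear as in $(a)$. Since this shear lies in $H$, the frame is good. So all hyperplanes containing $x_1$ are good in $V_0$, and we conclude by Lemma~\ref{lem:pencil} and Proposition~\ref{prop:criterion}.
\end{proof}

\begin{example}\label{ex:nagata}
Theorem~\ref{thm:modification} is false for $n=2$. Let $R=\C[t]$ and $f=x+y^2$. The automorphism
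$$(x-2tyf-t^2f^2,\;y+tf)$$
is a $tR$-shear of the neighbour $\Q f+\Q y$ of $V_0$, so it belongs to $\EA_2(R,tR)$. Its extension to $R[x/t,y]$, written in the variables $x/t$ and $y$, is Nagata's automorphism \eqref{eq:nagata}.
\end{example}

\section{Plane automorphisms over a discrete valuation ring}\label{sec:dvr}

In this section $\cO\supset\Q$ is a discrete valuation ring with uniformizer $t$, residue field $k$ and field of fractions $K$, and a bar denotes reduction modulo $t$. Since $\cO$ is local, $\SL_n(\cO)$ is generated by elementary matrices. So every element of $\TA_n(\cO)$ is the product of a matrix $\diag(1,\dots,1,c)$, where $c$ is its Jacobian determinant, and an element of $\EA_n(\cO)$. In particular $\TA_n(\cO)$ normalizes $\EA_n(\cO,t\cO)$.

We use the theorem of Jung and van der Kulk in its full form: over a field, $\GA_2$ is the free product of the affine group and the triangular group, amalgamated along their intersection. The same then holds for the subgroups of these groups on which the Jacobian determinant is $1$.

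\begin{definition}
An automorphism $\gamma=(\gamma_1,\gamma_2)\in\GA_2(\cO)$ is \emph{liftable} if $\gamma_1$ belongs to the ideal $\langle x,t\rangle\subset\cO[x,y]$. Its \emph{transform} is
$$\gamma'=\bigl(t^{-1}\gamma_1(tx,y),\;\gamma_2(tx,y)\bigr).$$
\end{definition}

If $\gamma$ is liftable, then $\bar\gamma_1$ is irreducible and divisible by $x$, so it is a nonzero scalar multiple of $x$. Thus the liftable automorphisms form the stabilizer of $\langle x,t\rangle$. The transform $\gamma'$ is the extension of $\gamma$ to $\cO[x/t,y]$, with $x/t$ renamed $x$. In particular $\gamma\mapsto\gamma'$ is a homomorphism into $\GA_2(\cO)$.

\begin{proposition}\label{prop:descent}
Let $G\subset\GA_2(\cO)$ be a subgroup which contains $\TA_2(\cO)$ and the transforms of all its liftable elements. Then $G=\GA_2(\cO)$.
\end{proposition}

\begin{proof}
Put $B=\cO[x,y]$. By a \emph{pair} we mean $(f,g)\in B^2$ with $K[f,g]=K[x,y]$. A pair is \emph{accessible} if it can be obtained from $(x,y)$ by finitely many steps of the following two kinds:
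\begin{enumerate}[(i)]
\item replace $(f,g)$ by $(\gamma_1(f,g),\gamma_2(f,g))$, where $\gamma\in G$;
\item replace $(f,g)$ by $(tf,g)$, provided that $\bar g\notin k$.
\end{enumerate}
Consecutive steps of the first kind can be merged into one.

\emph{Step 1: if $(f,g)$ is a pair and $(tf,g)$ is accessible, then $(f,g)$ is accessible.} Since $tf$ is not a variable of $B$, a step of the second kind occurs on the way to $(tf,g)$. Looking at the last such step, we find an accessible pair $(u,v)$ with $\bar v\notin k$, and $\gamma\in G$, such that
$$tf=\gamma_1(tu,v),\qquad g=\gamma_2(tu,v).$$
The first equation gives $\bar\gamma_1(0,\bar v)=0$ in $k[x,y]$. As $\bar v$ is transcendental over $k$, it follows that $\gamma$ is liftable. Hence $\gamma'\in G$, and $(f,g)=(\gamma_1'(u,v),\gamma_2'(u,v))$ is accessible.

Call a pair $(f,g)$ \emph{reduced} if $1,f,g$ is an $\cO$-basis of $B\cap(K+Kf+Kg)$.

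\emph{Step 2: every reduced pair is accessible.} For a finite dimensional $K$-subspace $M\subset K[x,y]$, the module $B\cap M$ is free of rank $\dim M$. If $M_1\subset M$ is a subspace, then $B\cap M_1$ is a direct summand of $B\cap M$. Consequently, if $M$ is spanned by $1$ and a system of variables of $K[x,y]$, then it is spanned by $1$ and a reduced pair. This pair is unique up to an affine automorphism over $\cO$, so whether it is accessible depends only on $M$.

By the theorem of Jung and van der Kulk over $K$, any such space is joined to $K+Kx+Ky$ by a finite chain in which consecutive members have the form
$$M=K+Kf+Kg,\qquad \tilde M=K+K(f+p(g))+Kg,$$
where $K[f,g]=K[x,y]$ and $p$ is a polynomial over $K$. We may change $g$ so that $1,g$ is a basis of $B\cap(K+Kg)$; then $\bar g\notin k$. Complete $g$ to reduced pairs $(f_0,g)$ for $M$ and $(\tilde f_0,g)$ for $\tilde M$. After clearing denominators we have a relation
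$$a\tilde f_0=bf_0+q(g),$$
where $a,b\in\cO\setminus\{0\}$ and $q$ is a polynomial over $\cO$. Suppose that $(f_0,g)$ is accessible. Then so are $(bf_0,g)$ and $(bf_0+q(g),g)=(a\tilde f_0,g)$. By repeated use of Step 1, $(\tilde f_0,g)$ is accessible. Step 2 follows by induction along the chain.

Now let $\phi\in\GA_2(\cO)$. The pair $(\phi(x),\phi(y))$ is reduced, hence accessible. A step of the first kind multiplies the Jacobian determinant of a pair by a unit, and a step of the second kind multiplies it by $t$. The Jacobian determinant of $\phi$ is a unit, so only steps of the first kind occur, and $\phi\in G$.
\end{proof}

To apply Proposition~\ref{prop:modification} more than once, we must return to the relative elementary group after each modification. The following lemma makes this possible.

\begin{lemma}\label{lem:congruence}
The kernel of the reduction map $\EA_2(\cO)\to\EA_2(k)$ is $\EA_2(\cO,t\cO)$.
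\end{lemma}

\begin{proof}
Put $N=\EA_2(\cO,t\cO)$; it is contained in the kernel. For $S=\cO$ or $k$, let $\mathcal A(S)$ be the group of affine automorphisms of $S[x,y]$ with determinant $1$, and let $\mathcal B(S)$ be the group of the automorphisms $(ax+p(y),a^{-1}y+b)$ over $S$. These two groups generate $\EA_2(S)$.

In terms of elementary matrices we have
$$\diag(a,a^{-1})=w(a)w(1)^{-1},\qquad w(a)=e_{12}(a)e_{21}(-a^{-1})e_{12}(a).$$
The class of $e_{ij}(c)$ modulo $N$ depends only on $\bar c$, so $\diag(a,a^{-1})\in N$ whenever $\bar a=1$. An element of $\mathcal A(\cO)$ or $\mathcal B(\cO)$ with trivial reduction is a product of such a matrix and of elementary automorphisms with trivial reduction. So it lies in $N$.

The reduction maps for $\mathcal A$, $\mathcal B$ and $\mathcal A\cap\mathcal B$ are surjective. We thus obtain homomorphisms from $\mathcal A(k)$ and $\mathcal B(k)$ to $\EA_2(\cO)/N$ which agree on the intersection. By the amalgamated product structure they define a surjective homomorphism $\EA_2(k)\to\EA_2(\cO)/N$. It is a section of the reduction map $\EA_2(\cO)/N\to\EA_2(k)$, which is therefore injective.
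\end{proof}

\begin{proposition}\label{prop:dvr}
If $\phi\in\GA_2(\cO)$ has Jacobian determinant $1$, then $\phi^{[1]}\in\EA_3(\cO)$.
\end{proposition}

\begin{proof}
We call the new variable $w$, and we put
$$G_1=\{\gamma\in\GA_2(\cO)\;;\;\gamma^{[1]}\in\EA_3(\cO,t\cO)\}.$$
This group is normalized by $\TA_2(\cO)$, so $G=\TA_2(\cO)\,G_1$ is a group. For every $\gamma\in G$ we have $\gamma^{[1]}\in\TA_3(\cO)$, and hence $\gamma^{[1]}\in\EA_3(\cO)$ if the Jacobian determinant is $1$. By Proposition~\ref{prop:descent} it remains to show that $\gamma'\in G$ for every liftable $\gamma\in G$.

We first reduce to the case $\gamma\in G_1$. Since $\bar\gamma_1$ is a scalar multiple of $x$, the automorphism $\gamma$ has the same reduction as some $\tau=(ax,by+p(x))$ with $a,b\in\cO^*$ and $p\in\cO[x]$. Both $\tau$ and $\tau'=(ax,by+p(tx))$ are tame. Replacing $\gamma$ by $\tau^{-1}\gamma$, we may assume that $\bar\gamma=\id$. Now write $\gamma=\theta\delta$ with $\theta\in\TA_2(\cO)$ and $\delta\in G_1$. Then $\bar\theta=\id$. By Lemma~\ref{lem:congruence}, $\theta$ is the product of a diagonal automorphism $(x,cy)$ and an element of $\EA_2(\cO,t\cO)\subset G_1$. The automorphism $(x,cy)$ is its own transform, so we may assume that $\gamma\in G_1$.

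Proposition~\ref{prop:modification} with $n=3$ now gives $(\gamma')^{[1]}\in U\cdot\EA_3(\cO,t\cO)$, where $U$ consists of the automorphisms $(x+q(y,w),\rho)$ with $\rho\in\EA_2(\cO)$ acting on $y,w$. Write $\gamma_1=x+t\,r(x,y)$. Then $\gamma'$ has the same reduction as the elementary automorphism
$$\sigma=(x+r(0,y),\,y),$$
and $\sigma^{[1]}\in U$. Hence
$$(\sigma^{-1}\gamma')^{[1]}=(x+q(y,w),\rho)\circ\epsilon,\qquad\rho\in\EA_2(\cO),\quad\epsilon\in\EA_3(\cO,t\cO).$$
Reducing modulo $t$, we get $\bar q=0$ and $\bar\rho=\id$. By Lemma~\ref{lem:congruence} we have $\rho\in\EA_2(\cO,t\cO)$, so the right hand side lies in $\EA_3(\cO,t\cO)$. Thus $\sigma^{-1}\gamma'\in G_1$ and $\gamma'\in G$.
\end{proof}

\section{Patching without new variables}\label{sec:patching}

We say that an automorphism is \emph{normalized} if it fixes the origin and its linear part is the identity.

\begin{proposition}\label{prop:patching}
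Let $R\supset\Q$ be an integral domain, let $n\geq3$, and let $\phi\in\GA_n(R)$ be normalized. If $\phi\in\EA_n(R_\fm)$ for every maximal ideal $\fm\subset R$, then $\phi\in\EA_n(R)$.
\end{proposition}

\begin{proof}
For an automorphism $\psi=(\psi_1,\dots,\psi_n)$ fixing the origin, and an indeterminate $T$, put
$$\psi_T=\bigl(T^{-1}\psi_i(Tx_1,\dots,Tx_n)\bigr)_{i=1,\dots,n}.$$
Its coefficients are polynomials in $T$. The map $\psi\mapsto\psi_T$ is a group homomorphism, and it takes elementary automorphisms to elementary ones. The automorphism $\phi_T$ specializes to $\id$ at $T=0$ and to $\phi$ at $T=1$. With a second indeterminate $S$, let
$$J=\{b\in R\;;\;\phi_{S+bT}\,\phi_S^{-1}\in\EA_n(R[S,T])\}.$$
The substitutions $T\mapsto rT$ and $S\mapsto S+b'T$ show that $J$ is an ideal. If $1\in J$, the proposition follows by putting $S=0$ and $T=1$. So it suffices to show that $J$ is not contained in any maximal ideal $\fm$.

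Choose $a\in R\setminus\fm$ with $\phi\in\EA_n(R_a)$. The conjugate of an elementary automorphism by a translation is elementary, and every elementary automorphism is the product of a translation and an elementary automorphism fixing the origin. Moving all translations to the left, we write $\phi$ as a translation times a product of elementary automorphisms over $R_a$ which fix the origin. The translation is trivial, since $\phi$ fixes the origin. Hence $\phi_T\in\EA_n(R_a[T])$.

Put $C=R_a[S,T]$ and $\chi(T)=\phi_{S+T}\,\phi_S^{-1}\in\EA_n(C)$. Modulo the normal subgroup $\EA_n(C,TC)$, every elementary automorphism is congruent to its specialization at $T=0$. Since $\chi(0)=\id$, it follows that $\chi(T)\in\EA_n(C,TC)$. For a further indeterminate $Z$ we therefore have
$$\chi(Z^2T)\in\EA_n\bigl(C[Z],Z^2C[Z]\bigr).$$
By Theorem~\ref{thm:generators}~$(2)$, the automorphism $\chi(Z^2T)$ is a finite product of shears $\exp(Zh_iD_{e_i})$ of the standard frame, where the $h_i$ have coefficients in $C[Z]$. Substitute $Z=a^N$. For large $N$ all these shears are defined over $R[S,T]$, and so they belong to $\EA_n(R[S,T])$. This shows that $a^{2N}\in J$.
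\end{proof}

\begin{proof}[Proof of Theorem~$\ref{thm:main}$]
If $R$ is a field, the statement follows from the theorem of Jung and van der Kulk. Otherwise every $R_\fm$ is a discrete valuation ring. After composing $\phi$ with a translation and an element of $\GL_2(R)$, we may assume that it is normalized. Its Jacobian determinant is a unit of $R[x,y]$, hence constant, hence equal to $1$. By Proposition~\ref{prop:dvr} we have $\phi^{[1]}\in\EA_3(R_\fm)$ for all $\fm$, and by Proposition~\ref{prop:patching} we get $\phi^{[1]}\in\EA_3(R)$.
\end{proof}

\section{Automorphisms of affine three-space}\label{sec:threespace}

\begin{corollary}\label{cor:threespace}
Let $k$ be a field of characteristic zero, and let $\Gamma\subset\GA_3(k)$ be the group generated by the affine automorphisms of $k[t,x,y]$ and all automorphisms which fix $t$. Then $\phi^{[1]}\in\TA_4(k)$ for every $\phi\in\Gamma$.
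\end{corollary}

\begin{proof}
It suffices to treat an automorphism which fixes $t$, and we apply Theorem~\ref{thm:main} with $R=k[t]$. Elementary automorphisms over $k[t]$ are elementary over $k$, and $\GL_2(k[t])$ is generated by elementary matrices and constant diagonal matrices.
\end{proof}

The group $\Gamma$ is strictly larger than $\TA_3(k)$ by \cite{SU04}, so the new variable cannot be omitted.

\begin{remark}
Let $R\supset\Q$ be a normal noetherian domain of any dimension, and let $\phi\in\GA_2(R)$ be normalized. The set of primes $\mathfrak p$ with $\phi^{[1]}\in\EA_3(R_{\mathfrak p})$ is open in $\Spec(R)$. By Proposition~\ref{prop:dvr} its complement has codimension at least two, and by Proposition~\ref{prop:patching} the automorphism $\phi^{[1]}$ is tame over every affine open subset of it. Our argument does not reach the remaining points, because the proof of Proposition~\ref{prop:descent} relies on the fact that only one prime element occurs in the denominators.
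\end{remark}

\begin{question}
Is $\phi^{[1]}$ tame for every $\phi\in\GA_2(\C[s,t])$?
\end{question}

\begin{thebibliography}{BEW12}

\bibitem[Ber02]{Ber02} J.~Berson, \emph{Stably tame coordinates}, J. Pure Appl. Algebra \textbf{170} (2002), 131--143.

\bibitem[BEW12]{BEW12} J.~Berson, A.~van den Essen and D.~Wright, \emph{Stable tameness of two-dimensional polynomial automorphisms over a regular ring}, Adv. Math. \textbf{230} (2012), 2176--2197.

\bibitem[Edo05]{Edo05} E.~Edo, \emph{Totally stably tame variables}, J. Algebra \textbf{287} (2005), 15--31.

\bibitem[EV01]{EV01} E.~Edo and S.~V\'en\'ereau, \emph{Length 2 variables of $A[x,y]$ and transfer}, Ann. Polon. Math. \textbf{76} (2001), 67--76.

\bibitem[Jun42]{Jun42} H.~W.~E. Jung, \emph{\"Uber ganze birationale Transformationen der Ebene}, J. Reine Angew. Math. \textbf{184} (1942), 161--174.

\bibitem[KZ99]{KZ99} S.~Kaliman and M.~Zaidenberg, \emph{Affine modifications and affine hypersurfaces with a very transitive automorphism group}, Transform. Groups \textbf{4} (1999), 53--95.

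\bibitem[Lew13]{Lew13} D.~Lewis, \emph{Strongly residual coordinates over $A[x]$}, arXiv:1304.1765.

\bibitem[Nag72]{Nag72} M.~Nagata, \emph{On automorphism group of $k[x,y]$}, Lectures in Mathematics, Kyoto University, no.~5, Kinokuniya, Tokyo, 1972.

\bibitem[Qui76]{Qui76} D.~Quillen, \emph{Projective modules over polynomial rings}, Invent. Math. \textbf{36} (1976), 167--171.

\bibitem[Sat83]{Sat83} A.~Sathaye, \emph{Polynomial ring in two variables over a D.V.R.: a criterion}, Invent. Math. \textbf{74} (1983), 159--168.

\bibitem[Smi89]{Smi89} M.~K. Smith, \emph{Stably tame automorphisms}, J. Pure Appl. Algebra \textbf{58} (1989), 209--212.

\bibitem[SU04]{SU04} I.~P. Shestakov and U.~U. Umirbaev, \emph{The tame and the wild automorphisms of polynomial rings in three variables}, J. Amer. Math. Soc. \textbf{17} (2004), 197--227.

\bibitem[Sus77]{Sus77} A.~A. Suslin, \emph{On the structure of the special linear group over polynomial rings}, Math. USSR Izv. \textbf{11} (1977), 221--238.

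\bibitem[Tit76]{Tit76} J.~Tits, \emph{Syst\`emes g\'en\'erateurs de groupes de congruence}, C. R. Acad. Sci. Paris S\'er. A \textbf{283} (1976), 693--695.

\bibitem[Vas81]{Vas81} L.~N. Vaserstein, \emph{On the normal subgroups of $\GL_n$ over a ring}, in: Algebraic $K$-theory (Evanston, 1980), Lecture Notes in Math. \textbf{854}, Springer, 1981, 456--465.

\bibitem[vdK53]{vdK53} W.~van der Kulk, \emph{On polynomial rings in two variables}, Nieuw Arch. Wiskunde (3) \textbf{1} (1953), 33--41.

\end{thebibliography}

\end{document}
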